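\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\let\kappa=\varkappa
\let\epsilon=\varepsilon
\let\phi=\varphi
\let\p\partial
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathrm H}
\def\cC{\mathcal C}
\def\cR{\mathcal R}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\renewcommand{\thesubsection}{\arabic{subsection}}
\numberwithin{equation}{subsection}

\begin{document}

\title[Legendrian isotopy and the Browder--Livesay invariant]
{Non-negative Legendrian isotopy in $ST^*M$\\ and the Browder--Livesay invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
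It is proved that no non-negative Legendrian isotopy joins two different fibres
of $ST^*M$ if $M$ is a free quotient of a homotopy $(4k+3)$-sphere by a group
containing an involution with non-zero Browder--Livesay invariant. Hence, the
converse of the contact Bott--Samelson theorem is false, and the existence of such
an isotopy is not determined by the homotopy type of~$M$. For closed
$(4k+3)$-manifolds with abelian fundamental group, there are no further
obstructions, and the isotopy exists precisely when $M$ has a Riemann metric all of
whose geodesics from some point return simultaneously. An application to causality
is given.
\end{abstract}

\maketitle

\subsection{Introduction}
For a connected manifold $M$ of dimension $m\ge2$, let $ST^*M$ be the bundle of rays
in $T^*M$ with its standard co-oriented contact structure. A Legendrian isotopy is
{\it non-negative\/} (respectively, {\it positive\/}) if the contact form is
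non-negative (respectively, positive) on the velocities of its points. Chernov and
Nemirovski~\cite[Theorem~1.1]{CN} showed that a non-negative isotopy between two
different fibres of $ST^*M$ can exist only if the universal cover of $M$ is compact.
We find an obstruction that survives when the universal cover is a sphere.
A free involution of a homotopy sphere is said to {\it desuspend\/} if it preserves
a smoothly embedded sphere of codimension one.

\begin{thm}
\label{main}
Suppose that the universal cover of $M$ is a homotopy sphere of dimension
$m=4k+3\ge7$ and that some deck transformation of order two does not desuspend.
Then no two different fibres of $ST^*M$ are connected by a non-negative Legendrian
isotopy.
\end{thm}

The strongest earlier restriction that we know of is the contact Bott--Samelson
theorem of Frauenfelder, Labrousse, and Schlenk~\cite{FLS}, see also
\cite[Theorem~1]{Da}. It says that if $M$ is closed and a fibre of $ST^*M$ lies on a
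positive Legendrian loop, then $\pi_1(M)$ is finite and the integral cohomology ring
of the universal cover is generated by one element. Dahinden~\cite{Da} added that if
the loop does not meet that fibre at intermediate times, then $M$ is simply connected
or homotopy equivalent to~$\R\mathrm P^m$.

These restrictions depend only on the homotopy type of~$M$. By contrast,
Theorem~\ref{main} applies to infinitely many manifolds simple homotopy equivalent to
$\R\mathrm P^{4k+3}$, see Example~\ref{examples}, whereas the geodesic flow of
$\R\mathrm P^{4k+3}$ itself is periodic. In particular, the contact Bott--Samelson
theorem has no converse.

For abelian fundamental groups, Theorem~\ref{main} supplies the only missing
obstruction. Recall that a {\it $Y^x_\ell$-metric\/} is a Riemann metric for which
every unit speed geodesic issuing from $x$ is back at $x$ at the time $\ell>0$,
see~\cite[Chapter~7]{Be}.

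\begin{thm}
\label{class}
Let $M$ be a closed connected manifold of odd dimension $m\ge7$ with abelian
fundamental group. If $m\equiv1\pmod4$, assume also that $\pi_1(M)$ has no elements
of order two. The following conditions are equivalent\/{\rm:}
\begin{itemize}
\item[a)] two different fibres of $ST^*M$ are connected by a non-negative Legendrian
isotopy\/{\rm;}
\item[b)] a fibre of $ST^*M$ lies on a positive Legendrian loop\/{\rm;}
\item[c)] $M$ admits a $Y^x_\ell$-metric\/{\rm;}
\item[d)] the universal cover of $M$ is a homotopy sphere and every deck
transformation of order two desuspends.
\end{itemize}
\end{thm}

The equivalence of (a) and (c) was known for $m=2$ and $3$, see
\cite[Example~8.3]{CN}. We do not obtain a classification of all manifolds
satisfying~(a). The cases left open are listed in Remark~\ref{open}. Consequences
for Lorentz geometry are discussed in~\S\ref{low}.

To prove Theorem~\ref{main}, we lift the isotopy to the universal cover, where it is
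disjoint from its image under the involution. A generating hypersurface for the lift
then produces a family of closed manifolds with free involutions. The
$\rho$-invariant is constant in this family, and we compute it at both ends.
Generating hypersurfaces go back to Eliashberg and Gromov~\cite{EG} and
Pushkar~\cite{Pu}. The construction in \S\ref{invol} is a variant of the difference
function of two generating functions; generating functions have been used to extract
smooth invariants of nearby Lagrangians in~\cite{AACK} and~\cite{AG}.
Theorem~\ref{class} requires in addition classical surgery in codimension two.

Manifolds, maps, and group actions are of class~$C^\infty$. Homology and cohomology
have real coefficients unless other coefficients are indicated.

\subsection{The Browder--Livesay invariant}
\label{rho}
In this section, manifolds are compact and oriented, and involutions preserve
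orientations. If $\tau$ is an involution of a $4j$-manifold $V$, let $\sign(\tau,V)$
be the signature of the form $x\cdot\tau y$ on $\HH_{2j}(V)$. Suppose that $V$ is
closed. By the $G$-signature theorem \cite[Proposition~6.15]{AS}, this number is zero
if $\tau$ is free, and it is the Euler number of the normal bundle of the fixed point
set if that set is an orientable manifold of dimension~$2j$.

Let $X$ be a closed $(4j-1)$-manifold with a free involution. For some $l\ge1$, the
union of $l$ copies of $X$ bounds a manifold $V$ with a free involution. The number
$$
\rho(X):=\frac1l\sign(\tau,V)
$$
depends only on the oriented equivariant diffeomorphism type of $X$, see
\cite[\S7]{AS}. Let $\Phi$ be a closed manifold of dimension divisible by four with
an arbitrary involution. Using $V\times\Phi$ as the bounding manifold, we get
\begin{equation}
\label{product}
\rho(X\times\Phi)=\rho(X)\sign(\tau,\Phi).
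\end{equation}

Browder and Livesay~\cite{BL} described the obstruction to desuspension, and
Hirzebruch and J\"anich~\cite{HJ} identified it with~$\rho$. The outcome is the
following, see also~\cite{LM}.

\begin{thm}
\label{desusp}
A free involution of a homotopy sphere $\Sigma$ of dimension $4k+3\ge7$ desuspends
if and only if $\rho(\Sigma)=0$.
\end{thm}

It is also shown in~\cite{BL} that in even dimensions $\ge6$, where free involutions
of homotopy spheres reverse orientation, all of them desuspend.

\begin{lem}
\label{paste}
Let $X=E\cup(U\sqcup\tau U)$ and $X'=E\cup(U'\sqcup\tau U')$ be closed
$(4j-1)$-manifolds with free involutions, glued along
$\p E=\p U\sqcup\tau\p U$, where $\p U=\p U'$. Assume that the involutions and the
orientations agree on~$E$. If $\HH_{2j-1}(\p E)=0$, then $\rho(X)=\rho(X')$.
\end{lem}

\begin{proof}
Glue $X\times[0,1]$ to $X'\times[0,1]$ along $E\times\{1\}$. The boundary of the
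resulting manifold $V$ consists of $X$, $-X'$, and two copies of $U\cup U'$
interchanged by the involution. A multiple of $U\cup U'$ bounds, so the last part has
zero $\rho$-invariant. Hence, $\rho(X)-\rho(X')=\pm\sign(\tau,V)$.

The manifold $V$ deformation retracts onto $X\cup_{\p E}(U'\sqcup\tau U')$. By the
Mayer--Vietoris sequence, $\HH_{2j}(V)$ is generated by cycles in $X$ and in
$U'\sqcup\tau U'\subset X'$. They can all be pushed into $\p V$, and so the
intersection form of $V$ vanishes.
\end{proof}

\subsection{Generating hypersurfaces}
Let $\Sigma$ be a homotopy sphere of dimension $m\ge2$ with a Riemann metric.
By a {\it ball\/} we mean a closed geodesic ball $D\subset\Sigma$ of small radius.
Its outward conormals form a Legendrian sphere $\Lambda_D\subset ST^*\Sigma$.
Let $P=\R^N\cup\{\infty\}$ be the $N$-sphere. For a function $F$ on $\Sigma\times P$,
put
$$
\cC(F):=\{F=0,\ d_PF=0\}.
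$$

\begin{df}
The function $F$ {\it generates\/} a Legendrian submanifold $L\subset ST^*\Sigma$ if
\begin{itemize}
\item[a)] $F<0$ on $\Sigma\times\{\infty\}$ and zero is a regular value of $F$;
\item[b)] the set $\cC(F)$ is cut out transversely;
\item[c)] the map $(y,p)\mapsto[d_\Sigma F(y,p)]$ is a diffeomorphism of $\cC(F)$
onto~$L$.
\end{itemize}
\end{df}

If $L=\Lambda_D$, then the Hessian of $F$ along $P$ is non-degenerate on $\cC(F)$.
Indeed, a vector in its kernel is tangent to $\cC(F)$ and projects to zero in
$\Sigma$, while the projection $\cC(F)\to\p D$ is a diffeomorphism. The index of this
Hessian will be called the {\it index\/} of~$F$.

The next proposition is a version of the homotopy lifting property for generating
hypersurfaces, cf.~\cite{EG} and~\cite{Pu}.

\begin{prop}
\label{gen}
Let $\{L_t\}_{t\in[0,1]}$ be a positive Legendrian isotopy with $L_0=\Lambda_{D_0}$.
There is a smooth family of functions $F_t$ on $\Sigma\times P$ generating $L_t$
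such that
\begin{itemize}
\item[a)] $\p F_t/\p t<0$ on $\cC(F_t)${\rm;}
\item[b)] the set $\{p\in P\mid F_0(y,p)\le0\}$ is acyclic for $y\notin D_0${\rm;}
\item[c)] $N>0$, and both $N$ and the index $\kappa$ of $F_0$ are divisible by $m-1$.
\end{itemize}
\end{prop}

\begin{proof}
Write $D_0=\{f\le0\}$, where $df\ne0$ on $\{|f|\le c\}$ for some $c>0$. Extend $L_t$
to a contact isotopy and lift it to a homogeneous Hamiltonian isotopy of the
complement of the zero section in $T^*\Sigma$. Its Hamiltonian $H_t(y,\zeta)$ has
degree one in the covector~$\zeta$. Set $H^\delta_t=\chi(|\zeta|/\delta)H_t$, where
$\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The flow of $H^\delta_t$ lifts to a
contact isotopy of $J^1\Sigma=T^*\Sigma\times\R$ in which the last coordinate obeys
$$
\dot z=\zeta\,\p_\zeta H^\delta_t-H^\delta_t
=\frac{|\zeta|}{\delta}\,\chi'\Bigl(\frac{|\zeta|}{\delta}\Bigr)H_t=O(\delta).
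$$
Let $\Gamma_t$ be the image of the $1$-jet graph of $f$ under this isotopy. If
$\delta$ is small, the compact part of the graph where $|f|\le c$ stays in
$\{|\zeta|>2\delta\}$ and so follows the homogeneous flow with constant~$z$. The rest
of the graph never reaches $\{z=0\}$. Thus, zero is a regular value of $z|_{\Gamma_t}$
and $\Gamma_t\cap\{z=0\}$ projects diffeomorphically onto~$L_t$.

By the theorem of Laudenbach--Sikorav and Chekanov, in the form given in
\cite[Proposition~5.1]{CN}, there is a smooth family of functions $S_t(y,\xi)$ on
$\Sigma\times\R^N$ with transversely cut out fibre critical sets such that
$$
\Gamma_t=\{(y,d_\Sigma S_t,S_t)\mid d_\xi S_t=0\}
$$
and $S_t$ equals a non-degenerate quadratic form $Q(\xi)$ for $|\xi|\ge R$. The usual
stabilisation by $\pm\eta^2$ preserves these properties, after cutting off $S_t-Q$
slowly in the new variable~$\eta$. Adding first negative and then positive squares, we
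make both $N$ and the index of the unique critical point of $S_0(y,\cdot)$ positive
multiples of $m-1$.

Choose a non-decreasing function $\beta$ vanishing exactly on $[0,R]$ and equal to
$1$ near infinity. Put
$$
F_t(y,\xi):=\frac{S_t(y,\xi)-\beta(|\xi|)|\xi|^4}{1+|\xi|^4}.
$$
In the coordinate $\xi'=\xi/|\xi|^2$ near $\infty$, this function is
$(Q(\xi')-1)/(1+|\xi'|^4)$, so it is smooth and negative there. If $|\xi|>R$ and the
numerator vanishes, then the derivative of the numerator along $\xi\,\p_\xi$ equals
$-2\beta|\xi|^4-\beta'|\xi|^5<0$. Hence, $\cC(F_t)=\{S_t=0,\ d_\xi S_t=0\}$, the
function $F_t$ generates $L_t$, and (c) holds.

Every point of $\cC(F_t)$ lies on a curve $(y(t),p(t))\in\cC(F_t)$. Differentiating
$F_t=0$ along it gives $\p F_t/\p t=-d_\Sigma F_t(\dot y)$. This is negative because
the isotopy is positive, which proves~(a).

Finally, fix $y\notin D_0$. The set $\{\xi\in\R^N\mid F_0(y,\xi)\le0\}$ is the
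disjoint union of the closed subset $\{S_0(y,\cdot)\le0\}$ and of
$\{0<Q(\xi)\le\beta(|\xi|)|\xi|^4\}$. Each of the two is a product with a closed
half-line. For the first, use the normalised gradient flow of $S_0(y,\cdot)$, whose
only critical value is $f(y)>0$. For the second, use the rays from the origin. So the
union has no compactly supported cohomology, and its one-point compactification is
acyclic. This proves~(b).
\end{proof}

\subsection{Homology of the fibres}
Let $F$ generate $L$. For a compact subset $K\subseteq\Sigma$, put
$$
W(K):=\{(y,p)\in K\times P\mid F(y,p)\le0\},\qquad
h_*(K):=\HH_*(W(K),K\times\{\infty\}).
$$
The relative groups $h_*(K,K')$ are defined in the obvious way. Over the complement
of the projection of $L$ to $\Sigma$, the triples $(P,W(y),\infty)$ form a smooth
locally trivial bundle.

We shall use the following observation twice. Let $Z$ be a compact manifold, $F$ a
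function on $Z\times P$ negative on $Z\times\{\infty\}$, and $v$ a vector field on $Z$
such that $dF(v)<0$ wherever $F=0$ and $d_PF=0$. For large $C$, the field
$v-C\nabla_PF$ decreases $F$ at all points of $\{F=0\}$. Cutting off the second term
near $Z\times\{\infty\}$, we get a lift of $v$ whose forward flow preserves
$\{F\le0\}$ and $Z\times\{\infty\}$. We call it a {\it monotone lift}.

\begin{lem}
\label{cell}
Let $F$ generate $\Lambda_D$. Let $x$ be the centre of $D$, let $D'$ be a slightly
larger concentric ball, and let $y\in\p D'$. Then
\begin{itemize}
\item[a)] $h_*(x)\to h_*(D')$ is an isomorphism\/{\rm;}
\item[b)] $h_*(D',y)$ is one-dimensional, and its degree is the index of $F${\rm;}
\item[c)] $h_*(\Sigma,D')\cong h_{*-m}(y)$.
\end{itemize}
\end{lem}

\begin{proof}
The inward radial vector field on $D'$ has a monotone lift. Its flow deforms $W(D')$
into $W(D'')$, where $D''$ is a smaller concentric ball inside $D$, and
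$W(D'')\cong D''\times W(x)$. This gives~(a). The same argument applies to the radius
$I$ from $x$ to $y$, so $h_*(D',y)\cong h_*(I,y)$. As we move along $I$ from $y$ to
$x$, exactly one critical value of the function on the fibre crosses zero. It does so
transversely from above, and the critical point is non-degenerate. Hence, $W(I)$ is
obtained from $W(y)$, up to homotopy, by attaching one cell of dimension equal to the
index of~$F$. This gives~(b). The closure of $\Sigma\setminus D'$ is a contractible
manifold bounded by $S^{m-1}$, and the bundle is trivial over it. So (c) follows by
excision and the K\"unneth formula.
\end{proof}

\begin{prop}
\label{fibre}
In the situation of Proposition~{\rm\ref{gen}}, suppose that $L_1=\Lambda_{D_1}$ for
a ball $D_1$ disjoint from~$D_0$. Then there is an integer $r\ge1$ such that for
$y\notin D_1$ the reduced Poincar\'e polynomial of $\{p\in P\mid F_1(y,p)\le0\}$ is
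$$
b(w)=w^\kappa\bigl(1+w^{m-1}+\dots+w^{(r-1)(m-1)}\bigr).
$$
\end{prop}

\begin{proof}
Denote by $W_t$ and $h^t_*$ the objects associated to $F_t$, and by $x_0$ the centre
of~$D_0$. By Proposition~\ref{gen}(b) and Lemma~\ref{cell}, the map
$h^0_*(x_0)\to h^0_*(\Sigma)$ is an isomorphism of one-dimensional spaces of
degree~$\kappa$.

Zero is a regular value of each $F_t$, so the manifolds $W_t(\Sigma)$ form a trivial
bundle over $[0,1]$. By Proposition~\ref{gen}(a), the field $\p/\p t$ on
$\Sigma\times[0,1]$ has a monotone lift. Its flow stays in that bundle and therefore
gives a homotopy equivalence $W_0(\Sigma)\to W_1(\Sigma)$ commuting with the
projections to $\Sigma$ and fixing $\Sigma\times\{\infty\}$. It follows that
$h^1_*(\Sigma)$ is one-dimensional of degree $\kappa$ and that
$h^1_*(x_0)\to h^1_*(\Sigma)$ is onto. Since $\Sigma\setminus D_1$ is connected and
contains $x_0$, the same is true with $x_0$ replaced by any $y\notin D_1$.

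Thus, the Poincar\'e polynomial of $h^1_*(\Sigma,y)$ is $w(b(w)-w^\kappa)$. By
Lemma~\ref{cell} and the exact sequence of the triple $(\Sigma,D_1',y)$, it differs
from $w^mb(w)$ by a single monomial with coefficient~$\pm1$. Hence,
$$
(1-w^{m-1})\,b(w)=w^\kappa\pm w^d
$$
for some integer~$d$. Substituting the roots of unity of order dividing $m-1$, we see
that the sign is negative and $d=\kappa+r(m-1)$ with $r\in\Z$. Then $r=b(1)$, and
$b(1)\ge1$ by the surjectivity established above.
\end{proof}

\subsection{A manifold with an involution}
\label{invol}
Let $Y$ be a closed oriented manifold with an orientation preserving
involution~$\iota$. For a function $a$ on $Y$, write $a'=a\circ\iota$. Call $a$
{\it admissible\/} if zero is a regular value of $a$ and the covectors $da$ and $da'$
are not positively proportional at any point of $\{a=a'=0\}$. Consider the function
$$
g:=(1+s)a-(1-s)a'
$$
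on $Y\times[-1,1]$, where $s$ is the coordinate on the interval.

\begin{df}
For an admissible function $a$, let
$$
X(a):=\{g=0\}\cup\bigl(\{a\le0\}\times\{1\}\bigr)\cup\bigl(\{a'\le0\}\times\{-1\}\bigr)
$$
and let $\tau(u,s):=(\iota u,-s)$.
\end{df}

Zero is a regular value of $g$ on $Y\times\{\pm1\}$. It is also a regular value in the
interior, because $g=\p_sg=0$ forces $a=a'=0$, and then
$(1+s)\,da-(1-s)\,da'\ne0$ by admissibility. So $\{g=0\}$ is a compact manifold, and
the other two pieces of $X(a)$ cap off its boundary. Since $g\circ\tau=-g$, rounding
the corners makes $X(a)$ a closed manifold with the involution~$\tau$. We orient it as
the cycle $\p\{g\le0\}+Y\times\{-1\}$, so that both caps are oriented as~$Y$. The
involution reverses the orientation of $Y\times[-1,1]$ and interchanges the sides of
$\{g=0\}$. Hence, it preserves the orientation of~$X(a)$.

By the equivariant Ehresmann theorem, the oriented equivariant diffeomorphism type of
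$X(a)$ is constant in a smooth family of admissible functions. Note also that if $c$
is a positive function on $Y$, then the substitution
$$
\frac{1+\tilde s}{1-\tilde s}=\frac{c\circ\iota}{c}\cdot\frac{1+s}{1-s}
$$
identifies $X(a)$ with $X(ca)$ equivariantly over~$Y$. Thus, $X(a)$ is determined
by the domain $\{a\le0\}$, and this is true over any invariant part of~$Y$.

For the rest of this section, $m=4k+3\ge7$ and $N$ is a positive multiple of $m-1$.
In particular, $N$ is even.

\begin{lem}
\label{model}
Let $A=\{f\le0\}\subset P$, where $f$ is a Morse function with zero as a regular
value. Suppose that the homology of $A$ has total dimension $r+1$ and is concentrated
in degrees divisible by $m-1$. Take $Y=P\times P$, $\iota(p,q)=(q,p)$, and
$a(p,q)=f(p)$, and put $\Phi=X(a)$. Then
\begin{itemize}
\item[a)] $\sign(\tau,\Phi)=\pm2r${\rm;}
\item[b)] $\HH^j(\Phi)=0$ for $j\equiv\frac{m-1}2\pmod{m-1}$.
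\end{itemize}
\end{lem}

\begin{proof}
The function $a$ is clearly admissible and $\dim\Phi=2N$. The fixed point set of
$\tau$ is $\{p=q,\ s=0\}\cong P$. Its normal bundle consists of the vectors
$(v,-v,c)$ annihilated by $dg$, and so it is isomorphic to
$$
\nu=\{(v,c)\in TP\oplus\R\mid df(v)+cf=0\}.
$$
The section $(-f\nabla f,|\nabla f|^2)$ of $\nu$ vanishes exactly at the critical
points of~$f$. At such a point, $\nu_p=T_pP$, and the orientation of $\nu$ as the
kernel of a nowhere vanishing linear form differs from that of $T_pP$ by the sign
of~$f(p)$. Since $N$ is even, the linearisation of the section has determinant of sign
$(-1)^{\ind p}$. Therefore, up to a global sign, the Euler number of $\nu$ is
$$
\sum_{f(p)>0}(-1)^{\ind p}-\sum_{f(p)<0}(-1)^{\ind p}=\chi(P)-2\chi(A)=-2r.
$$
Now (a) follows from the $G$-signature theorem.

To prove (b), put $Z=\{f=0\}$ and $P_\pm=\{\pm f>0\}$, and count degrees
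modulo~$m-1$. The groups $\HH^*(P)$, $\HH^*(A)$, and
$\HH^*_c(P_-)\cong\HH_{N-*}(A)$ lie in degree~$0$. By the exact sequences of the pairs
$(P,A)$ and $(A,Z)$, the group $\HH^*_c(P_+)$ lies in degrees $0$ and $1$, and
$\HH^*(Z)$ lies in degrees $-1$ and~$0$. The manifold $\Phi$ has a filtration by
closed subsets with successive differences
$$
(A\times P)\sqcup(P\times A),\qquad Z\times Z\times(-1,1),\qquad
(P_+\times P_+)\sqcup(P_-\times P_-).
$$
Indeed, if $|s|<1$ and $g=0$, then either $a=a'=0$, or $a$ and $a'$ have the same sign
and determine~$s$. By the K\"unneth formula, the compactly supported cohomology of
these pieces lies in degrees $-1,0,1,2$. Hence, so does $\HH^*(\Phi)$. None of these
residues equals $(m-1)/2$, because $m\ge7$.
\end{proof}

Let $T$ be a free involution of~$\Sigma$. It preserves orientation by the Lefschetz
theorem. Given a function $F$ generating $L\subset ST^*\Sigma$, take
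$$
Y=\Sigma\times P\times P,\qquad \iota(y,p,q)=(Ty,q,p),\qquad a(y,p,q)=F(y,p).
$$
If $da$ and $da'$ are positively proportional at a point of $\{a=a'=0\}$, then both
$(y,p)$ and $(Ty,q)$ belong to $\cC(F)$, and $[d_\Sigma F(y,p)]\in L\cap TL$.
So $a$ is admissible whenever $L\cap TL=\varnothing$. In that case, we write $X_F$ for
$X(a)$. This is a closed manifold of dimension $m+2N\equiv3\pmod4$ with a {\it free\/}
involution.

\begin{prop}
\label{formula}
Let $F$ generate $\Lambda_D$, where $D\cap TD=\varnothing$. Suppose that for
$y\notin D$ the homology of $W(y)$ has total dimension $r+1$ and is concentrated in
degrees divisible by $m-1$. Then
$$
\rho(X_F)=\pm2r\,\rho(\Sigma).
$$
\end{prop}

\begin{proof}
Enlarge $D$ to a ball $D'$ disjoint from $TD'$. Over the contractible manifold
$\Sigma\setminus\operatorname{int}D'$, there is a smooth family of orientation
preserving diffeomorphisms $\psi_y$ of $P$ taking $W(y)$ to a fixed domain~$A$.
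Let $\Phi$ be the manifold associated to $A$ in Lemma~\ref{model}. Over
$\Sigma^\circ:=\Sigma\setminus\operatorname{int}(D'\cup TD')$, the map
$$
(y,p,q)\longmapsto(y,\psi_y(p),\psi_{Ty}(q))
$$
commutes with $\iota$ and takes $\{a\le0\}$ to $\Sigma^\circ\times A\times P$. Hence,
the part of $X_F$ over $\Sigma^\circ$ is equivariantly diffeomorphic to
$E=\Sigma^\circ\times\Phi$. The parts over $D'$ and $TD'$ are interchanged by~$\tau$.

The boundary of $E$ consists of two copies of $S^{m-1}\times\Phi$. By
Lemma~\ref{model}(b), the middle homology of this product is
$$
\HH_{N+\frac{m-1}2}(\Phi)\oplus\HH_{N-\frac{m-1}2}(\Phi)=0.
$$
Thus, $\rho(X_F)=\rho(\Sigma\times\Phi)$ by Lemma~\ref{paste}. It remains to apply
(\ref{product}) and Lemma~\ref{model}(a).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\Sigma$ be the universal cover of $M$ and let $T$ be a deck transformation of
order two that does not desuspend. Then $\rho(\Sigma)\ne0$ by Theorem~\ref{desusp}.

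Assume that two different fibres of $ST^*M$ are connected by a non-negative Legendrian
isotopy. A non-negative isotopy of compact Legendrians with disjoint ends can be
replaced by a positive one with the same ends \cite[Lemma~2.2]{CN}. Lift the positive
isotopy to $ST^*\Sigma$. At each moment, the lift projects injectively to $ST^*M$ and
is therefore disjoint from its image under~$T$. Now apply to the entire lift the
time-$\epsilon$ map of the co-geodesic flow of a $T$-invariant metric. For small
$\epsilon>0$, we obtain a positive isotopy $\{L_t\}_{t\in[0,1]}$ such that
$$
L_t\cap TL_t=\varnothing,\qquad L_0=\Lambda_{D_0},\qquad L_1=\Lambda_{D_1},
$$
where $D_0$ and $D_1$ are disjoint balls with $D_i\cap TD_i=\varnothing$.

Let $F_t$ be the functions from Proposition~\ref{gen}. The manifolds $X_{F_t}$ are
defined for all $t$, and hence
$$
\rho(X_{F_0})=\rho(X_{F_1}).
$$
By Proposition~\ref{gen}(b), the function $F_0$ satisfies the hypotheses of
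Proposition~\ref{formula} with $r=0$. So the left hand side is zero.
By Propositions~\ref{gen}(c) and~\ref{fibre}, the function $F_1$ satisfies them with
some $r\ge1$. So the right hand side is $\pm2r\rho(\Sigma)\ne0$, a contradiction.\qed

\begin{cor}
\label{loops}
Let $M$ be as in Theorem~{\rm\ref{main}}. Then no fibre of $ST^*M$ lies on a positive
Legendrian loop. Consequently, $M$ has no $Y^x_\ell$-metric, and $ST^*M$ has no
positive loop of contactomorphisms and, in particular, no periodic Reeb flow.
\end{cor}

\begin{proof}
We argue as in \cite[Corollary~8.1]{CN}. Compose a positive loop based at $ST_x^*M$
with the contact lift of a small isotopy of $M$ moving~$x$. Positivity is an open
condition, so we get a positive isotopy between different fibres, which is impossible.
Each of the other objects in the statement would move a fibre along a positive loop.
\end{proof}

\begin{exm}
\label{examples}
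Let $M=S^m/G$ be a spherical space form with $m=4k+3\ge7$ and $|G|$ even, for instance
$\R\mathrm P^m$. The involution in $G$ is $T=-\mathrm{id}$, and its $\rho$-invariant
is zero. The surgery group $L_0(\Z[\Z/2])$ contains an element whose equivariant
signature is eight times the trivial representation, see \cite[\S13A]{Wa}. Inducing
it to $G$ gives a class $\lambda\in L^s_0(\Z[G])$ with $\sign(T,\lambda)=4|G|$. By
Wall's realisation theorem \cite[Theorem~5.8]{Wa}, for each $j\in\Z$ there is a smooth
normal cobordism with surgery obstruction $j\lambda$ from $M$ to a simple homotopy
equivalent manifold~$M_j$. On the universal cover of $M_j$, the involution has
$\rho=\pm4j|G|$.

Thus, Theorem~\ref{main} and Corollary~\ref{loops} apply to the pairwise
non-diffeomorphic manifolds $M_j$, $j\ge1$, although their conclusions fail for~$M$.
In particular, $ST^*M_j$ is not contactomorphic to $ST^*M$.\qed
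\end{exm}

\subsection{Invariant knots and returning geodesics}
Let $\Sigma$ be a homotopy sphere of odd dimension $m\ge7$ with a free action of
$G=\Z/n$, $n\ge1$. We say that $M=\Sigma/G$ {\it splits\/} if there is a $G$-invariant
homotopy sphere $K\subset\Sigma$ of codimension two such that $\Sigma\setminus K$ is
homotopy equivalent to a circle.

The construction below is in the spirit of those of Weinstein \cite[Appendix~C]{Be}
and B\'erard-Bergery~\cite{BB}. It presents $\Sigma$ as a geodesic join of a circle
and~$K$. Such a structure on the Gromoll--Meyer sphere was found by Dur\'an and
P\"uttmann~\cite{DP}.

\begin{prop}
\label{metric}
If $M$ splits, then the exterior of $K/G$ in $M$ is diffeomorphic to
$S^1\times D^{m-1}$ and $M$ admits a $Y^x_{2\pi}$-metric.
\end{prop}

\begin{proof}
Let $\nu$ be the normal bundle of $B=K/G$, and let $E$ be the exterior of~$B$. The
manifold $E$ is aspherical, so its fundamental group is torsion free. This group
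contains $\Z$ with finite index and is therefore isomorphic to~$\Z$. The inclusion
$\p E\subset E$ is an isomorphism on $\pi_1$, because this is true for the pre-images
in~$\Sigma$.

Both $M$ and $B$ are orientable by the Lefschetz theorem, so $\nu$ is a complex line
bundle. Since $\HH^2(B;\Z)=\operatorname{Hom}(G,S^1)$, we have $\nu=K\times_G\C$ for
a character of~$G$. The character is injective, for its kernel embeds in
$\pi_1(\p E)=\Z$. The argument in $\C$ thus defines a fibration
$$
\theta:\p E=K\times_GS^1\longrightarrow\R/\tfrac{2\pi}n\Z
$$
with fibre~$K$. By the Browder--Levine theorem~\cite{BLe}, such a fibration of the
boundary extends over any compact manifold of dimension $\ge6$ with the same
fundamental group $\Z$ and finitely generated homotopy groups. The fibre of the
extension over $E$ is contractible, has simply connected boundary, and has dimension
$m-1\ge6$. So it is a disc. By Cerf's theorem~\cite{Ce}, the group of orientation
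preserving diffeomorphisms of this disc is connected. Hence, we may identify $E$ with
$(\R/\frac{2\pi}n\Z)\times D^{m-1}$ so that $\theta$ is the first projection.

Let $c$ be the core circle of~$E$. Using the radial coordinates in $D^{m-1}$ and in
$\nu$, write $M\setminus(c\cup B)=\p E\times(0,\frac\pi2)$, where the second
coordinate $\phi$ tends to $0$ at $c$ and to $\frac\pi2$ at~$B$. Consider the metric
$$
d\phi^2+\cos^2\!\phi\,d\theta^2+\gamma_\phi.
$$
Here $\gamma_\phi$ is a metric on $\ker d\theta\subset T\p E$, extended by zero on a
complementary line field. For small $\phi$, let $\gamma_\phi$ be $\sin^2\phi$ times
the round metric of the factor $S^{m-2}=\p D^{m-1}$. For $\phi$ near $\frac\pi2$, let
it be the pull-back of a fixed metric on~$B$. In between, interpolate both the metrics
and the line fields. The result extends smoothly over $c$, where it is locally the
round metric of $S^m$, and over $B$, where it is locally the product of $K$ with a
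round cap.

On $\Sigma$, the angle $\theta$ lifts to $\R/2\pi\Z$, and the pre-image $\tilde c$ of
$c$ is a closed geodesic of length~$2\pi$. The map $(\phi,\theta)$ is a Riemann
submersion of $\Sigma\setminus\tilde c$ onto the open unit hemisphere with latitude
$\phi$ and longitude~$\theta$. Since the metric is round near $\tilde c$, a geodesic
starting on $\tilde c$ either runs along $\tilde c$ or initially has constant
$S^{m-2}$-coordinate. In the second case, it is horizontal for the submersion, remains
so, and projects to a great semicircle. In both cases, it arrives at the opposite
point of $\tilde c$ at the time~$\pi$. Applying this twice, we see that it is back at
its starting point at the time~$2\pi$. The same then holds in~$M$.
\end{proof}

\subsection{Splitting in codimension two}
We keep the notation of the previous section. The next statement is a consequence of
classical surgery theory. Its counterparts for topological structure sets can be found
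in \cite[\S14E]{Wa} and \cite[\S6]{MW}.

\begin{prop}
\label{split}
The manifold $M=\Sigma/G$ splits if $n$ is odd. It also splits if $n$ is even,
$m\equiv3\pmod4$, and the involution $T\in G$ desuspends.
\end{prop}

\begin{proof}
Write $M=C\cup(S^1\times D^{m-1})$, where the circle generates $\pi_1(M)$. The
universal cover of $C$ is the exterior of a circle in $\Sigma$, and the inclusion of
a meridian sphere $S^{m-2}$ into it is a homotopy equivalence. So the homotopy fibre
of $\p C\subset C$ is a circle. Every circle fibration is fibre homotopy equivalent
to a linear one. Hence, $(C,\p C)\simeq(D\nu,S\nu)$ for a plane bundle $\nu$ over~$C$.
This equivalence is simple, because it is homotopic to the zero section on $C$ and
the Whitehead group of $\pi_1(\p C)=\Z$ vanishes. By the Thom isomorphism, $C$ is a
simple Poincar\'e complex of formal dimension $m-2\ge5$. We have thus obtained a
Poincar\'e embedding of codimension two in $M$ with complement $S^1\times D^{m-1}$.

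Put $\cR=\Z[\pi_1(\p C)]=\Z[u,u^{-1}]$ with $\bar u=u^{-1}$. The fibre of $S\nu$
represents~$u^n$. We use the following three results.

\smallskip
(i) (Wall \cite[\S11]{Wa}, see also \cite[\S7.2]{Ra}.) The Poincar\'e embedding is
realised by a smooth submanifold if and only if an obstruction
$$
\vartheta(M)\in LN_{m-2}(\Z\to\Z/n)
$$
vanishes. The groups $LN_*(\Z\to G)$ are bordism groups of such embedding problems.
They are the relative groups of the transfer maps
$L^s_j(\Z[G])\to L^s_{j+2}(\cR\to\Z[G])$ defined by the disc bundle.

(ii) (Ranicki \cite[\S7.8]{Ra}, following Matsumoto~\cite{Ma}.) The group
$LN_j(\Z\to\Z/n)$ is isomorphic to the $\epsilon$-quadratic $L$-group
$L_j(\cR,\epsilon)$, where $\epsilon=u^n$ is the class of the fibre.

(iii) (Shaneson~\cite{Sh}.) $L_j(\cR)\cong L_j(\Z)\oplus L_{j-1}(\Z)$, where the second
summand is given by the product with a circle.

\smallskip
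A submanifold as in (i) is homotopy equivalent to $C$ and its exterior is a homotopy
circle. So $M$ splits if $\vartheta(M)=0$.

Multiplication of forms by $u$ identifies $L_j(\cR,\epsilon)$ with
$L_j(\cR,u^2\epsilon)$. By (ii), the obstruction group therefore depends only on the
parity of~$n$. For $n=1$, the transfer in (i) is the product with $(D^2,S^1)$, which
is an isomorphism by~(iii). Hence, the obstruction group is zero for all odd~$n$. This
proves the first assertion. If $n$ is even and $m\equiv3\pmod4$, then
\begin{equation}
\label{LN}
LN_{m-2}(\Z\to\Z/n)\cong L_1(\Z)\oplus L_0(\Z)\cong\Z.
\end{equation}

Passing to covers with fundamental group $\Z/2\subset\Z/n$ defines a homomorphism
$$
LN_{m-2}(\Z\to\Z/n)\longrightarrow LN_{m-2}(\Z\to\Z/2)
$$
taking $\vartheta(M)$ to $\vartheta(\Sigma/T)$. This homomorphism is non-zero. Indeed,
Example~\ref{examples} provides a free action of $\Z/n$ on a homotopy sphere $\Sigma'$
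whose involution $T'$ does not desuspend. The manifold $\Sigma'/T'$ does not split by
Corollary~\ref{loops} and Proposition~\ref{metric}, so $\vartheta(\Sigma'/T')\ne0$.
By (\ref{LN}), the homomorphism is then injective, and it suffices to show that
$\vartheta(\Sigma/T)=0$.

By assumption, $\Sigma$ contains a $T$-invariant sphere of even dimension $m-1\ge6$.
The involution of that sphere desuspends again, see~\S\ref{rho}, giving a
$T$-invariant sphere $K$ of dimension $m-2$. The complement $\Sigma\setminus K$ is
the union of two contractible pieces whose intersection has two contractible
components. So it is a homotopy circle and $\Sigma/T$ splits. By
Proposition~\ref{metric}, the exterior of $K/T$ is a tubular neighbourhood of a
circle generating $\pi_1(\Sigma/T)$. Such a circle is unique up to isotopy. Hence,
$K/T$ realises the Poincar\'e embedding associated to $\Sigma/T$, and
$\vartheta(\Sigma/T)=0$.
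\end{proof}

\subsection{Proof of Theorem~\ref{class}}
The co-geodesic flow shows that (c) implies (b), and the proof of
Corollary~\ref{loops} shows that (b) implies~(a).

Assume (a). By \cite[Lemma~2.2]{CN}, there is a positive isotopy from $ST^*_xM$ to
$ST^*_yM$ for some $x\ne y$. A diffeomorphism of $M$ interchanging $x$ and $y$ turns
it into a positive isotopy in the opposite direction. Concatenating the two and
smoothing the corners, we get a positive loop. By the theorem of Frauenfelder,
Labrousse, and Schlenk quoted in the introduction, the universal cover $\Sigma$ is
closed and $\HH^*(\Sigma;\Z)$ is generated by one element. Some power of this element
generates $\HH^m(\Sigma;\Z)=\Z$. Since $m$ is odd, the element has odd degree and its
square is torsion. So its degree is $m$, and $\Sigma$ is a homotopy sphere. Now (d)
follows from Theorem~\ref{main} if $m\equiv3\pmod4$, and from the absence of
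involutions otherwise.

Finally, assume (d). A finite abelian group acting freely on a homotopy sphere has
periodic cohomology and is therefore cyclic. Thus, $M$ splits by
Proposition~\ref{split}, and (c) holds by Proposition~\ref{metric}.\qed

\begin{rem}
\label{open}
In dimensions $4k+3\ge7$, the implication (a)$\Rightarrow$(d) holds for every
fundamental group. For non-abelian groups, we can only prove that (d) implies (c) for
each quotient of $\Sigma$ by a cyclic subgroup of $\pi_1(M)$. If $m\equiv1\pmod4$ and
$\pi_1(M)$ is cyclic of even order, the group in (\ref{LN}) is replaced by $\Z/2$, and
we do not know whether this Arf invariant obstructs~(a). Even dimensions and
dimension five are not treated here.
\end{rem}

\subsection{Legendrian Low Conjecture}
\label{low}
The light rays of a globally hyperbolic spacetime with a smooth spacelike Cauchy
surface $M$ form a contact manifold isomorphic to $ST^*M$. The rays through a given
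event form a Legendrian sphere, its {\it sky}. Two skies are {\it unlinked\/} if they
are disjoint and their union is Legendrian isotopic to a pair of fibres. The
{\it Legendrian Low Conjecture\/} asserts that two events are causally related exactly
when their skies are not unlinked, see \cite[\S10]{CN} for details.

The conjecture was proved in~\cite{CN} for Cauchy surfaces with non-compact universal
cover. Chernov~\cite{Ch} extended this to the Cauchy surfaces excluded by the contact
Bott--Samelson theorem. It turns out that the conjecture may hold for all spacetimes
with a given Cauchy surface and fail for a spacetime with a homotopy equivalent one.

\begin{cor}
The Legendrian Low Conjecture is true for every globally hyperbolic spacetime whose
Cauchy surface satisfies the hypotheses of Theorem~{\rm\ref{main}}. If $M$ is as in
Theorem~{\rm\ref{class}}, then the conjecture fails for some globally hyperbolic
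spacetime with Cauchy surface $M$ if and only if conditions {\rm(a)--(d)} hold.
\end{cor}

\begin{proof}
The proof of \cite[Theorem~10.4]{CN} shows that a pair of causally related events with
unlinked skies gives a non-negative Legendrian isotopy between two different fibres of
$ST^*M$. So a failure of the conjecture implies~(a). Together with
Theorem~\ref{main}, this proves the first assertion. Conversely, if $\bar g$ is a
$Y^x_\ell$-metric on $M$, then the conjecture fails for
$(M\times\R,\bar g\oplus-dt^2)$ by \cite[Example~10.5]{CN}.
\end{proof}

\end{document}
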